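\documentclass{amsart}
\usepackage{amssymb}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\A}{\mathbf A}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\frp}{\mathfrak p}
\DeclareMathOperator{\Sel}{Sel}
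\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ur}{\mathrm{ur}}

\begin{document}
\title[Tate--Shafarevich groups in anticyclotomic towers]{On Tate--Shafarevich groups and Heegner points\\ in anticyclotomic towers at arbitrary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve of conductor $N$, let $K$ be a Heegner field for $N$, and let $\ell\nmid ND_K$ be a prime. We prove that for \emph{every} prime $p\ne\ell$, the $p$-primary Tate--Shafarevich group of $E$ is eventually constant in the anticyclotomic $\Z_\ell$-extension of $K$. This is the analogue of Washington's theorem on class groups. The prime $p$ may be Eisenstein, additive, non-split in $K$, or equal to $2$. We also show that on the $X_1(N)$-optimal curve, Heegner points generate almost all isotypic components of the Mordell--Weil group at $p$. Both results hold for modular abelian varieties with maximal real multiplication. As an application, we obtain the $p$-part of the BSD formula for the new parts of $E$ in high layers of the tower, at every semistable prime $p\neq\ell$.
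\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Statement of the main results}
Let $f\in S_2(\Gamma_0(N))$ be a newform, and let $\cO_f$ be the ring of integers of its coefficient field. Fix an imaginary quadratic field $K$ and a prime $\ell$ such that
\begin{itemize}
\item[(H1)] every prime dividing $N$ splits in $K$;
\item[(H2)] $\ell\nmid N$, and some prime other than $\ell$ ramifies in $K$.
\end{itemize}
Let $K_\infty=\bigcup_jK_j$ be the anticyclotomic $\Z_\ell$-extension of $K$, with $[K_j:K]=\ell^j$, and put $\Gamma=\Gal(K_\infty/K)$.

Keller and Yin \cite{KY}, extending \cite{CGLS}, study the $p$-primary Selmer groups of $f$ in this tower when $p=\ell$ is an odd Eisenstein prime that splits in $K$. We study the primes $p\ne\ell$. The model is Washington's theorem \cite{Wa} that the $p$-part of the class number is bounded in the cyclotomic $\Z_\ell$-extension of an abelian field.

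\begin{maintheorem}\label{A}
Let $A'/\Q$ be any abelian variety in the isogeny class attached to $f$ on which $\cO_f$ acts; for instance, any elliptic curve of conductor $N$. For every prime $p\ne\ell$ there is a $j_0$ such that restriction
\[
\Sha(A'/K_{j_0})[p^\infty]\longrightarrow\Sha(A'/K_j)[p^\infty]
\]
is an isomorphism for all $j\ge j_0$.
\end{maintheorem}

There is no hypothesis on the residual representation, on the reduction at $p$, or on the behaviour of $p$ in $K$.

At an Eisenstein prime, the divisibility of a Heegner point depends on the member of the isogeny class. Let $A$ be the member for which $H_1(A(\C),\Z)$ is the $\cO_f$-span of the image of $H_1(X_1(N)(\C),\Z)$. If $\cO_f=\Z$, this is the $X_1(N)$-optimal curve. Let $\frp\mid p$ be a prime of $\cO_f$. For a finite order character $\chi$ of $\Gamma$ with values in an unramified extension $\cO$ of $\cO_{f,\frp}$, we define in \S\ref{heeg} a Heegner point
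\[
z_\chi\in A_\chi(K):=\bigl(A(\Qbar)\otimes_{\cO_f}\cO(\chi)\bigr)^{G_K}.
\]

\begin{maintheorem}\label{B}
Let $\frp\nmid\ell$ be any prime of $\cO_f$. For all but finitely many $\chi$, the $\cO$-module $A_\chi(K)$ is free of rank one with basis $z_\chi$.
\end{maintheorem}

For an elliptic curve $E$ attached to $f$, put
\[
B_j=\mathrm{Res}_{K_j/K}E\,/\,\mathrm{Res}_{K_{j-1}/K}E.
\]
This is an abelian variety over $K$ of dimension $\ell^j-\ell^{j-1}$. Let $c_1$ be the Manin constant of the $X_1(N)$-optimal curve.

\begin{maintheorem}\label{C}
Let $p\ne\ell$ be a prime not dividing $c_1$; this holds whenever $p^2\nmid N$. For all large $j$, the rank and the analytic rank of $B_j/K$ both equal $\dim B_j$, and
\[
\ord_p\Bigl(\frac{L^*(B_j/K,1)}{\Omega_{B_j}\,\mathrm{Reg}_{B_j}}\Bigr)
=\ord_p\Bigl(\frac{\mathrm{Tam}(B_j/K)\,\#\Sha(B_j/K)[p^\infty]}{\#B_j(K)_{\mathrm{tors}}\,\#B_j^\vee(K)_{\mathrm{tors}}}\Bigr).
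\]
Here $L^*$ is the leading coefficient, and the period $\Omega_{B_j}$ includes the discriminant factor.
\end{maintheorem}

\subsection{Method of proof and outline of the paper}
A bound for the $\chi$-part of $\Sha$ that is independent of $\chi$ would not prove Theorem~\ref{A}, since $K_j/K$ has $\ell^j$ characters. We must show that the $\chi$-part is zero. The bounded error terms usually accepted at Eisenstein primes and at $p=2$ therefore have to be eliminated.

In Section~\ref{alg} we run Kolyvagin's descent with a single auxiliary prime. Since $\chi$ is ramified at $\ell$ and $A[p^\infty]$ is not, rational torsion plays no role. The descent yields a determinant identity between the Heegner class and an arbitrary Selmer class, valid for every residual image. Together with global duality, it computes the Selmer group of every lattice, provided that the Heegner class is nonzero in each of finitely many fixed directions.

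In Section~\ref{an} we prove this non-vanishing by the method of Cornut and Vatsal. A theorem of Ihara shows that each direction gives a non-constant function on supersingular points. This is where the choice of $A$ is needed. Equidistribution of CM points then applies to each of these functions.

Section~\ref{proofs} deduces the three theorems.

\subsection{Examples}
Take $K=\Q(\sqrt{-7})$ and $\ell=3$. Theorems~\ref{A} and~\ref{C} apply to the curves of conductor $11$ at $p=5$, an Eisenstein prime that is inert in $K$. Theorem~\ref{A} also applies to $y^2=x^3-x$ at $p=2$, where the reduction is additive and the residual representation is trivial.

\subsection{Relation to previous works}
Vatsal \cite{V02,V03} and Cornut \cite{Co} proved the non-triviality of Heegner points in $K_\infty$, and non-triviality modulo $p$ under restrictions on $p$. Bertolini and Darmon \cite{BD} extended Kolyvagin's descent to ring class characters. For a fixed non-CM curve, their methods address the primes $p$ outside a finite set. What is new here is the treatment of all $p\ne\ell$ and of all members of the isogeny class. Nekov\'a\v r \cite{Ne} proves finiteness of the $\chi$-part of $\Sha$ at all primes, but his bounds carry error terms.

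Most of our tools come from these papers. The use of Ihara's theorem, the use of Ratner's theorem (in the form given in \cite{CV}) and the treatment of the genus subgroup are due to Cornut and Vatsal. The trace argument in \S\ref{nv} goes back to Washington and Sinnott and is used in \cite{V03}. The cocycle in \S\ref{koly} is McCallum's; see \cite{Gr}. The role of the $X_1(N)$-lattice at Eisenstein primes was recognised by Stevens \cite{St}, and Vatsal \cite{V05} related it to Heegner points.

For Hilbert modular forms, non-vanishing modulo a prime is studied in \cite{Hil} under an irreducibility hypothesis. The BSD formula announced in \cite{OA} concerns elliptic curves over $\Q$ and does not cover the varieties $B_j$.

\subsection{Future work}
Our results fall short of the two main open problems in this circle of ideas. The first is the BSD formula at every prime for an \emph{individual} modular abelian variety or twist of analytic rank at most one. Our $j_0$ is ineffective and depends on $p$, so we obtain nothing for a given $\chi$. The second is the cyclotomic analogue of Theorem~\ref{A}, together with Greenberg's $\mu=0$ conjecture; see \cite{GZ,PT} for the latter at large primes. We know of no cyclotomic substitute for Theorem~\ref{cv} below.

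\subsection{Notation}
Fix $\frp\mid p\ne\ell$ and an element $\varpi\in\frp\smallsetminus\frp^2$. Fix a finite field $k_0$ containing the quadratic extension of $\cO_f/\frp$ and a primitive $\ell^2$-th root of unity. Given $\chi$, let $k$ be the field generated over $k_0$ by the reductions of its values. Let $\cO$ be the unramified extension of $\cO_{f,\frp}$ with residue field $k$, and let $F$ be its fraction field. Thus $k$ and $\cO$ depend on $\chi$, while $k_0$ does not.

We write $M_\chi$ for the twist of an $\cO[G_K]$-module $M$ by $\chi$, and $c\in G_\Q$ for a complex conjugation. Write $\cO_K=\Z[\vartheta]$. Let $R_m=\Z+m\cO_K$, let $K[m]$ be its ring class field, and put $\cG_n=\Gal(K[\ell^n]/K)$. The conductor of $\chi$ is $\ell^n$, where $n$ is minimal such that $\chi$ factors through $\cG_n$.

\section{Algebraic side}\label{alg}

\subsection{Selmer groups}
Put
\[
T=T_\frp A\otimes_{\cO_{f,\frp}}\cO,\quad V=T\otimes_\cO F,\quad W_0=A[\frp]\otimes_{\cO_f/\frp}k_0,\quad W=W_0\otimes_{k_0}k.
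\]
Multiplication by $\varpi$ on $A_\chi=A(\Qbar)\otimes_{\cO_f}\cO(\chi)$ is surjective with kernel $W_\chi$. We use the symbol $A_\chi$ over local fields as well. Since $f$ has trivial character, there is a perfect alternating pairing $\det\colon T\times T\to\cO(1)$.

Let $H^1_f(K_v,V_\chi)$ be the Bloch--Kato subspace. It is orthogonal to $H^1_f(K_v,V_{\chi^{-1}})$. For $G_K$-stable lattices $T_1\subset T_2$ in $V$, the local condition on $T_{i,\chi}$ is its preimage, and the one on $(V/T_i)_\chi$ is its image. On $(T_2/T_1)_\chi$ we take the image of the condition on $T_{2,\chi}$. This is also the preimage of the condition on $(V/T_1)_\chi$, because the condition on $T_{2,\chi}$ contains all torsion classes. We write $\Sel(-)$ for the resulting Selmer groups over $K$.

These are the Kummer conditions \cite[Example~3.11]{BK}. More precisely, let $H$ be the field cut out by $\chi$, whose degree over $K$ is prime to $p$. If $T'$ is the lattice of $A'$, there is an exact sequence
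\begin{equation}\label{kummer}
0\to A'_\chi(K)\otimes F/\cO\to\Sel((V/T')_\chi)\to\bigl(\Sha(A'/H)\otimes_{\cO_f}\cO(\chi)\bigr)^{\Gal(H/K)}\to0.
\end{equation}

For $v\mid N$, let $\Phi_v$ be the geometric component group of the N\'eron model of $A$ at $v$.

\begin{definition}
A character $\chi$ of conductor $\ell^n$, $n\ge2$, is \emph{admissible} if
\begin{itemize}
\item[(a)] $\chi^2$ is ramified at every prime above $\ell$;
\item[(b)] for every $v\mid N$, Frobenius has no nonzero fixed element on $\Phi_v\otimes_{\cO_f}\cO(\chi^{\pm1})$.
\end{itemize}
\end{definition}

All but finitely many $\chi$ are admissible. Indeed, the inertia groups above $\ell$ are open in $\Gamma$. By (H1), each $v\mid N$ has a Frobenius of infinite order in $\Gamma$ (see Lemma~\ref{genus}), and reduction modulo $\varpi$ is injective on $\ell$-power roots of unity. \emph{For the rest of this section $\chi$ is admissible.}

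Since $V$ is unramified at $\ell$, condition (a) shows that no subquotient of $V_\chi$ has nonzero invariants at a place $v\mid\ell$. Local duality and the local Euler characteristic formula then give $H^1(K_v,W_\chi)=0$ for $v\mid\ell$. Global invariants vanish as well, so
\begin{equation}\label{kernel}
\Sel((T_2/T_1)_\chi)=\ker\bigl(\Sel((V/T_1)_\chi)\to\Sel((V/T_2)_\chi)\bigr).
\end{equation}
The unramified $H^1$ of an abelian variety is that of its component group \cite[Proposition~I.3.8]{Mi}. Apply this over $H$ and use (b). We obtain
\begin{equation}\label{lang}
H^1\bigl(K_v^{\ur}/K_v,A_\chi(K_v^{\ur})\bigr)=0\qquad\text{for all finite }v\nmid\ell,
\end{equation}
including $v\mid p$. The same statements hold for $\chi^{-1}$.

\begin{lemma}\label{dual}
Let $T'\supset T$ be a $G_K$-stable lattice with $C=T'/T\cong\cO/\varpi^a$. Then
\[
\length\Sel((\varpi^{-a}T/T')_\chi)\le a+\length\Sel(C_{\chi^{-1}}).
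\]
\end{lemma}

\begin{proof}
The lattices dual to $T$ and $T'$ are $T$ and $\varpi^aT'$. So the Cartier dual of $C_{\chi^{-1}}$ is $(\varpi^{-a}T/T')_\chi$, and the local conditions on these two modules are orthogonal. Hence the group on the left lies in the dual Selmer group $\Sel^\perp$ of $C_{\chi^{-1}}$.

Let $\mathcal L_v$ be the local conditions on $C_{\chi^{-1}}$. As there are no global invariants, Wiles's formula \cite[Theorem~8.7.9]{NSW} reads
\[
\frac{\#\Sel(C_{\chi^{-1}})}{\#\Sel^\perp}=\prod_v\frac{\#\mathcal L_v}{\#H^0(K_v,C_{\chi^{-1}})}.
\]
The archimedean factor is $1/\#C$. For $v\mid\ell$ the denominator is $1$. For any other finite $v$, the group $\mathcal L_v$ is the kernel of the map to $H^1(K_v,A_{\chi^{-1}})$. By \eqref{lang} it contains the unramified classes, which number $\#H^0(K_v,C_{\chi^{-1}})$. So every finite factor is at least $1$.
\end{proof}

\subsection{Heegner points}\label{heeg}
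We use the model of $X_1(N)$ over $\Q$ that classifies elliptic curves with a point of order $N$. Let $\pi\colon X_1(N)\to A$ be the natural map, based at a rational cusp. The diamond operators act trivially on $A$, and $T_r$ acts as $a_r=a_r(f)$ for primes $r\nmid N$. Hence
\begin{equation}\label{constants}
\pi(\langle d\rangle x)-\pi(x)\quad\text{and}\quad\pi(T_rx)-a_r\pi(x)\quad\text{are constants in }A(\Q).
\end{equation}

Fix an ideal $\mathfrak N$ with $\cO_K/\mathfrak N\cong\Z/N$ and an elliptic curve $\mathbf E/\Qbar$ with CM by $\cO_K$. Choose a basis $e_1,e_2$ of its adelic Tate module such that $e_1/N$ generates $\mathbf E[\mathfrak N]$, and such that $e_2=\vartheta e_1$ at $\ell$. This embeds $\widehat K^\times$ in $\GL_2(\A_f)$.

For $y\in\GL_2(\A_f)$, let $x(y)\in X_1(N)(\Qbar)$ be the curve isogenous to $\mathbf E$ with Tate module $y\widehat\Z^2$, together with the point $ye_1/N$. By the theory of complex multiplication, $x(y)$ is defined over $K^{\mathrm{ab}}$ and $[t]x(y)=x(ty)$, where $t\mapsto[t]$ is the suitably normalised Artin map.

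Let $\alpha_n=\diag(1,\ell^n)\in\GL_2(\Q_\ell)$ and $x_n=x(\alpha_n)$. For a prime $r\nmid N\ell$ inert in $K$, let $x_{n,r}=x(\alpha_n\beta_r)$, where $\beta_r=\diag(1,r^{-1})\in\GL_2(\Q_r)$. These points lie above Heegner points of $X_0(N)$ of conductors $\ell^n$ and $r\ell^n$. Put
\[
\rho=[1+\ell^{n-1}\vartheta],\qquad Q=(1-\rho)\pi(x_n),\qquad Q_r=(1-\rho)\pi(x_{n,r}),
\]
where $1+\ell^{n-1}\vartheta$ is viewed as an idele supported at $\ell$. The element $\rho$ is a product of inertia elements above $\ell$. It has order $\ell$ on $K[r\ell^n]$ and generates $\Gal(K[\ell^n]/K[\ell^{n-1}])$, so $\chi(\rho)\ne1$.

The prime $r\cO_K$ splits completely in $K[\ell^n]$. The extension $K[r\ell^n]/K[\ell^n]$ is totally ramified above $r$, and its group $G_r$ is cyclic of order $r+1$.

\begin{lemma}\label{relations}
We have $Q\in A(K[\ell^n])$, $Q_r\in A(K[r\ell^n])$ and $\Tr_{G_r}Q_r=a_rQ$. For every $\sigma\in G_K$ and every place of $\Qbar$ above $r$, the reduction of $\sigma Q_r$ is the image of the reduction of $\sigma Q$ under the $r$-power Frobenius.
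\end{lemma}

\begin{proof}
The groups $\widehat R_{\ell^n}^\times$ and $\widehat R_{r\ell^n}^\times$ move $x_n$ and $x_{n,r}$, respectively, by diamond operators. The orbit of $x_{n,r}$ under $\cO_{K,r}^\times$ is the divisor $T_rx_n$. Since $1-\rho$ kills $A(\Q)$, the first three assertions follow from \eqref{constants}.

The point $\sigma x_{n,r}$ is the image of $\sigma x_n$ under an isogeny of degree $r$. The reduction of $\sigma x_n$ is supersingular, so this isogeny reduces to Frobenius. Applying this to $\sigma$ and to $\sigma\rho$ gives the last assertion.
\end{proof}

We now define
\[
z_\chi=\sum_{\sigma\in\cG_n}\sigma Q\otimes\chi(\sigma)\in A_\chi(K),
\]
and we let $z\in\Sel(W_\chi)$ be its Kummer class. The factor $1-\rho$ changes this sum only by the unit $1-\chi(\rho)^{-1}$. It lets us descend to the ring class field without summing over the diamond operators, whose number may be divisible by $p$.

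\subsection{A Kolyvagin argument}\label{koly}
Let $L=H(A[\frp])$, a Galois extension of $\Q$. A suitable inertia element above $\ell$ is central in $\Gal(L/K)$ and acts on $W_\chi$ by a scalar different from $1$. Hence $H^1(L/K,W_\chi)=0$. A class $s\in H^1(K,W_\chi)$ is therefore determined by its restriction to $G_L$. This restriction is a homomorphism $s\colon G_L\to W$ satisfying
\begin{equation}\label{equiv}
s(g\sigma g^{-1})=\chi(g)\,g\,s(\sigma)\qquad(g\in G_K).
\end{equation}
The formula $s^c(g)=c\,s(cgc)$ gives an isomorphism $\Sel(W_\chi)\to\Sel(W_{\chi^{-1}})$.

\begin{lemma}\label{recip}
Let $r\nmid N\ell pD_K$ be a prime with a Frobenius element $\Fr\in G_\Q$ that agrees with $c$ on $L$. Then for every $s'\in\Sel(W_{\chi^{-1}})$,
\[
\det\bigl(c\,z(\Fr^2),\,s'(\Fr^2)\bigr)=0.
\]
\end{lemma}

\begin{proof}
The prime $r$ is inert in $K$. Comparing traces and determinants on $W$ shows that $\varpi$ divides $a_r$ and $r+1$ in $\cO$.

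Put $M=K[r\ell^n]$, and let $Y$ be the submodule of $A(M)\otimes_{\cO_f}\cO(\chi)$ fixed by $\rho$. It is a Galois-stable direct summand. It is torsion-free, because $\rho$ acts on the torsion submodule by the scalar $\chi(\rho)\not\equiv1\pmod\varpi$.

Choose a set $\Sigma\subset\Gal(M/K)$ of representatives for $\cG_n$ with $\rho\Sigma=\Sigma$, and a generator $\tau$ of $G_r$. Put
\[
y=\sum_{\sigma\in\Sigma}\sigma Q_r\otimes\chi(\sigma)\in Y,\qquad D=\sum_{i=1}^{r}i\tau^i.
\]
By Lemma~\ref{relations}, $(\tau-1)DQ_r=(r+1)Q_r-a_rQ$. So $Dy$ is independent of $\Sigma$ modulo $\varpi$, and hence $(g-1)Dy\in\varpi Y$ for all $g\in G_K$. Thus $b(g)=\varpi^{-1}(g-1)Dy$ is a well-defined cocycle on $\Gal(M/K)$ with values in $Y$, and
\[
b(\tau)=\frac{r+1}{\varpi}\,y-\frac{a_r}{\varpi}\,z_\chi.
\]
Choose $\tilde y\in A_\chi$ with $\varpi\tilde y=Dy$. Then $\kappa(g)=(g-1)\tilde y-b(g)$ defines a class in $H^1(K,W_\chi)$ whose image in $H^1(K,A_\chi)$ is $-b$.

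The extension $M/K$ is unramified outside $r\ell$. By \eqref{lang}, $\kappa$ satisfies the local condition at every $v\nmid r\ell$. For $v\mid\ell$ the local cohomology is zero. Global reciprocity therefore shows that the local pairing of $\kappa$ and $s'$ at $r$ vanishes.

To compute this pairing, denote by a bar the reduction at the place that defines $\Fr$. Reduction is injective on $W$. Let $g$ be an inertia element lifting $\tau$. Since $g$ acts trivially on reductions and $\bar y=\Fr\,\bar z_\chi$, we get
\[
\kappa(g)=\Bigl(\frac{a_r}{\varpi}-\frac{r+1}{\varpi}\Fr\Bigr)\bar z_\chi .
\]
The Eichler--Shimura relation $\Fr^2-1=a_r\Fr-(r+1)$, applied to a $\varpi$-division point of $\bar z_\chi$, gives
\[
z(\Fr^2)=\Bigl(\frac{a_r}{\varpi}\Fr-\frac{r+1}{\varpi}\Bigr)\bar z_\chi .
\]
As $\Fr^2\bar z_\chi=\bar z_\chi$, it follows that $\kappa(g)=c\,z(\Fr^2)$.

Finally, $G_{K_r}$ acts trivially on $W_{\chi^{\pm1}}$ and on $\mu_p$, the class $s'$ is unramified at $r$, and $g$ generates tame inertia modulo $p$-th powers. So the local pairing is a nonzero multiple of $\det(\kappa(g),s'(\Fr^2))$.
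\end{proof}

\begin{proposition}\label{det}
Let $s\in\Sel(W_\chi)$, and let $Z_s\subset W\oplus W$ be the $k$-span of the pairs $(z(\sigma),s(\sigma))$ for $\sigma\in G_L$. Then $\det(u,w)=0$ for all $(u,w)\in Z_s$.
\end{proposition}

\begin{proof}
Let $\sigma\in G_L$. By Chebotarev's theorem, we may apply Lemma~\ref{recip} to $s'=s^c$ and to a Frobenius element that agrees with $c\sigma$ on a sufficiently large finite extension. Since $(c\sigma)^2=(c\sigma c)\sigma$, this gives
\[
\det\bigl(c\,z(\sigma)+z^c(\sigma),\ c\,s(\sigma)+s^c(\sigma)\bigr)=0.
\]
So the quadratic form $\det(cu+u',cw+w')$ on $W^4$ vanishes on the image of the homomorphism $(z,s,z^c,s^c)\colon G_L\to W^4$. This image is an additive group, so the associated bilinear form vanishes on it too. Hence the quadratic form vanishes on its $k$-span $Z$.

Conjugate by an inertia element above $\ell$ and use \eqref{equiv}. By (a), we find that $Z$ is stable under $\diag(\zeta,\zeta,\zeta^{-1},\zeta^{-1})$ for some $\zeta\ne\zeta^{-1}$. Thus $Z$ contains $(u,w,0,0)$ for every $(u,w)\in Z_s$, and $\det(cu,cw)=0$.
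\end{proof}

\subsection{Selmer groups of all lattices}

\begin{definition}
We call $z_\chi$ \emph{primitive} if, for every nonzero linear form $\xi\colon W_0\to k_0$, extended $k$-linearly to $W$, the map $\xi\circ z\colon G_L\to k$ is nonzero.
\end{definition}

\begin{theorem}\label{algmain}
Suppose that $z_\chi$ and $z_{\chi^{-1}}$ are primitive. Then $z_\chi$ is a basis of $A_\chi(K)$, and $\Sel((V/T')_\chi)\cong F/\cO$ for the lattice $T'$ of every $A'$ as in Theorem~\ref{A}.
\end{theorem}

\begin{proof}
\emph{Step 1: if $C\subset W$ is a $G_K$-stable line defined over $k_0$, then $\Sel(C_{\chi^{\pm1}})=0$.}
Let $s\in\Sel(C_\chi)\subset\Sel(W_\chi)$. Choose a generator $e\in W_0$ of $C$ and put $\xi=\det(-,e)$. Every element of $Z_s$ has the form $(u,\lambda e)$, and Proposition~\ref{det} says that $\xi(u)\lambda=0$ on $Z_s$. A vector space is not the union of two proper subspaces, and $\xi(u)$ is not identically zero by primitivity. So $\lambda=0$ on $Z_s$, that is, $s=0$. The same argument applies to $\chi^{-1}$.

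\emph{Step 2: $\Sel(W_\chi)=kz$.}
We know that $z\ne0$. Suppose first that $W$ is irreducible over $k[G_K]$, and let $s\in\Sel(W_\chi)$. By \eqref{equiv}, the first projection $Z_s\to W$ is onto. If $(0,w)\in Z_s$, then adding it to the other elements of $Z_s$ and using Proposition~\ref{det} gives $\det(u,w)=0$ for all $u\in W$, so $w=0$. Thus $Z_s$ is the graph of an endomorphism of $W$. By Proposition~\ref{det} again, every vector is an eigenvector of this endomorphism. It is therefore a scalar, and $s\in kz$.

Suppose now that $W$ is reducible. Then it has a stable line $C$ defined over $k_0$. This is clear if $G_K$ acts by scalars. Otherwise a stable line is an eigenline of a non-scalar matrix over $\cO_f/\frp$, and so is defined over the quadratic extension. By Step~1, $\Sel(W_\chi)$ injects into $\Sel((W/C)_\chi)$. The latter has dimension at most $1$, by Step~1 for $\chi^{-1}$ and Lemma~\ref{dual} with $a=1$.

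\emph{Step 3: the lattice $T$.}
Write $S(T')=\Sel((V/T')_\chi)$. The module $A_\chi(K)$ is free, and $z_\chi\notin\varpi A_\chi(K)$. By \eqref{kernel} and Step~2, $S(T)[\varpi]$ is one-dimensional. Now \eqref{kummer} shows that $A_\chi(K)=\cO z_\chi$ and $S(T)\cong F/\cO$.

\emph{Step 4: the other lattices.}
After scaling, we may assume that $T\subset T'$ and $T'/T\cong\cO/\varpi^a$ with $a\ge1$. The line $(T'/T)[\varpi]$ is defined over $\cO_f/\frp$. By Step~1, the finite modules $\Sel((T'/T)_{\chi^{\pm1}})$ have no $\varpi$-torsion, so they vanish. Consider the natural maps
\[
S(T)\xrightarrow{\ i\ }S(T')\xrightarrow{\ i'\ }S(\varpi^{-a}T)\cong S(T).
\]
By \eqref{kernel} and Lemma~\ref{dual}, $i$ is injective and $\ker i'$ has length at most $a$. The composite $i'i$ is multiplication by $\varpi^a$ on $F/\cO$. It is surjective, and its kernel has length $a$. It follows that $\ker i'$ lies in the image of $i$, and hence that $i$ is surjective.
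\end{proof}

\section{Analytic side}\label{an}

In this section we show that $z_\chi$ is primitive for all but finitely many $\chi$. There are only finitely many linear forms $\xi\colon W_0\to k_0$, so we fix one nonzero $\xi$ throughout.

\subsection{Functions on supersingular points}
Fix a prime $q\nmid6N\ell pD_K$ and a place of $\Qbar$ above it whose Frobenius $\Fr_q$ agrees with $c$ on $K(\mu_N,A[\frp])$. Then $q$ is inert in $K$ and $q\equiv-1\pmod N$. In particular, all supersingular points of $X_1(N)$ and of the full level curve $X(N)$ are rational over $\F_{q^2}$. Here $X(N)$ denotes one geometrically connected component.

\begin{theorem}[Ihara \cite{Ih}]\label{ihara}
The degree zero divisors supported on supersingular points generate the group of $\F_{q^2}$-points of the Jacobian $J(N)$ of $X(N)$.
\end{theorem}

Let $G=\GL_2(\A_f^q)$, where $\A_f^q$ is the ring of finite adeles away from $q$. Let $\cT\subset G$ be the group of finite ideles of $K$ away from $q$. The reduction of $\mathbf E$ is supersingular. Its prime-to-$q$ quasi-isogenies form a subgroup $\cB\subset G$, namely the group of elements of the quaternion algebra ramified at $\{q,\infty\}$ that are units at $q$. For $y\in G$, the reduction $\bar x(y)$ depends only on $\cB y$, and every supersingular point of $X_1(N)$ arises in this way.

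Let $\cF$ be the space of functions $\cB\backslash G\to k_0$ that are right invariant under some open subgroup. The group $G$ acts on $\cF$ by right translation. Let $\cE\subset\cF$ be the subspace of functions that factor through the determinant. Using the Kummer map $\delta\colon A(\F_{q^2})\to H^1(\F_{q^2},W_0)=W_0$, define
\[
\phi\in\cF,\qquad\phi(y)=\xi\bigl(\delta(\pi(\bar x(y)))\bigr).
\]
This function is right invariant under $\GL_2(\Z_v)$ for every prime $v\nmid Nq$.

\begin{lemma}\label{noneis}
$\phi\notin\cE$.
\end{lemma}

\begin{proof}
Suppose that $\phi\in\cE$. The determinant maps $\cB$ onto the positive rationals that are units at $q$, and it maps the level subgroup of $X_1(N)$ onto $\prod_{v\ne q}\Z_v^\times$. So $\phi$ is constant. By Theorem~\ref{ihara}, the composite
\[
J(N)(\F_{q^2})\to A(\F_{q^2})\xrightarrow{\ \xi\delta\ }k_0
\]
is zero. For any abelian variety $J/\F_{q^2}$, Kummer theory identifies $J(\F_{q^2})\otimes\Z_p$ with $T_pJ/(\Fr_q^2-1)$. Hence $\xi$ kills the image of $T_pJ(N)$ in $W_0$.

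The group $\Gamma_1(N)$ is generated by $\Gamma(N)$ and a parabolic element, so $T_pJ(N)\to T_pJ_1(N)$ is onto. By the definition of $A$, the image of $T_pJ_1(N)$ spans $W_0$. Thus $\xi=0$, a contradiction.
\end{proof}

\begin{lemma}\label{strong}
Let $v\ne q$ be a prime and $h\in\cF$. If the stabiliser of $h+\cE$ in $\SL_2(\Q_v)$ strictly contains $\SL_2(\Z_v)$, then $h\in\cE$.
\end{lemma}

\begin{proof}
Since $\SL_2(\Z_v)$ is a maximal subgroup, the stabiliser is all of $\SL_2(\Q_v)$. This group acts trivially on $\cE$, so $\gamma\mapsto\gamma h-h$ is a homomorphism $\SL_2(\Q_v)\to\cE$. It is zero, because $\SL_2(\Q_v)$ is perfect. By strong approximation, a function in $\cF$ that is invariant under $\SL_2(\Q_v)$ is invariant under $\SL_2(\A_f^q)$.
\end{proof}

Let $\ell^m$ be the number of $\ell$-power roots of unity in $k_0$, and put $u(x)=\left(\begin{smallmatrix}1&0\\x&1\end{smallmatrix}\right)\in\GL_2(\Q_\ell)$. For each prime $v\mid D_K$ with $v\ne\ell$, choose a uniformiser $\pi_v\in K_v^\times\subset\cT$. For an injective character $\psi\colon\Z/\ell^m\to k_0^\times$, put
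\[
\phi_\psi=\sum_{b\bmod\ell^m}\psi(b)\,u(b/\ell^m)\phi,\qquad
h_\psi=\prod_{v\mid D_K,\ v\ne\ell}(1+\pi_v)\,\phi_\psi .
\]

\begin{proposition}\label{h}
$h_\psi\notin\cE$ for every injective $\psi$.
\end{proposition}

\begin{proof}
The matrices $\diag(1,d)$ with $d\in\Z_\ell^\times$ permute the $\phi_\psi$ transitively. So if one of them lies in $\cE$, then so does
\[
\sum_\psi\phi_\psi=\ell^m\Bigl(\phi-\ell^{-1}\sum_{b\bmod\ell}u(b/\ell)\phi\Bigr).
\]
In that case $u(1/\ell)$ fixes $\phi+\cE$, contrary to Lemmas~\ref{noneis} and~\ref{strong}. Hence $\phi_\psi\notin\cE$.

Now apply the factors $1+\pi_v$ one at a time. Since $v\nmid N$ by (H1), the function $h\notin\cE$ to which $1+\pi_v$ is applied is invariant under $\GL_2(\Z_v)$. If $(1+\pi_v)h\in\cE$, then $h+\cE$ is also fixed by $\pi_v\SL_2(\Z_v)\pi_v^{-1}$. This group is not contained in $\SL_2(\Z_v)$, because $\det\pi_v$ has valuation one. That contradicts Lemma~\ref{strong}.
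\end{proof}

\subsection{Equidistribution of CM points}
The group
\[
\cG=\varprojlim\cG_n=\widehat K^\times\Big/K^\times\Z_\ell^\times\prod_{v\ne\ell}\cO_{K,v}^\times
\]
has finite torsion subgroup $\Delta$, and $\cG/\Delta=\Gamma$. The map $\cT\to\cG$ is onto, since $q$ is inert. Let $\Delta_1\subset\Delta$ consist of the elements represented by an idele with trivial $\ell$-component.

\begin{lemma}\label{genus}
An idele with trivial $\ell$-component has finite order in $\cG$ if and only if its ideal is fixed by $c$. The group $\Delta_1$ is an $\F_2$-vector space with basis the classes of the $\pi_v$ for $v\mid D_K$, $v\ne\ell$.
\end{lemma}

\begin{proof}
We have $K\cap\Q_\ell=\Q$ inside $K\otimes\Q_\ell$. So such an idele is trivial in $\cG$ exactly when its ideal is generated by a rational number. Some power of an ideal has this property exactly when the ideal is fixed by $c$. Such an ideal is uniquely the product of a rational ideal and distinct ramified primes.
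\end{proof}

For a compact open subgroup $U\subset G$, the determinant induces a map
\[
{\det}_U\colon\cB\backslash G/U\longrightarrow\det(\cB)\backslash(\A_f^q)^\times/\det U.
\]
The following consequence of Ratner's theorems is \cite[Corollary~2.10]{CV}, applied to the algebra $M_2(\Q)$, the set $S=\{q\}$, and the $\ell$-isogeny class of $\mathbf E$.

\begin{theorem}[Cornut--Vatsal]\label{cv}
Let $U\subset G$ be compact open. Let $t_1,\dots,t_e\in\cT$ be such that the $\ell$-component of $t_i/t_{i'}$ is not in $K^\times\Q_\ell^\times$ for $i\ne i'$. Then the following holds for all sufficiently large $n$. If $t\in\cT$ and $y_1,\dots,y_e\in G$ satisfy $\det_U(y_i)=\det_U(tt_i\alpha_n)$ for all $i$, then there is a $t'\in\cT$ with $t't_i\alpha_n\in\cB y_iU$ for all $i$.
\end{theorem}

From now on, $t_1,\dots,t_e\in\cT$ are representatives of $\Delta/\Delta_1$. They satisfy the hypothesis of Theorem~\ref{cv}, because $K^\times$ and $\Q_\ell^\times$ map trivially to $\cG$.

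\begin{proposition}\label{indep}
For all sufficiently large $n$ and every injective $\psi$, there is a $t\in\cT$ with $\sum_ih_\psi(tt_i\alpha_n)\ne0$.
\end{proposition}

\begin{proof}
Choose $U$ fixing all the $h_\psi$. Away from $\ell$ we can take the level subgroup of $X_1(N)$, replaced by an Iwahori subgroup at each $v\mid D_K$. Then $\det U\supset\prod_{v\ne\ell,q}\Z_v^\times$. So the target of $\det_U$ is the Galois group of a subfield of $\Q(\mu_{\ell^\infty})$. By (H2) this subfield is linearly disjoint from $K$, and hence $\cT$ maps onto the target.

Let $n$ be as in Theorem~\ref{cv}, and suppose that the sum vanishes for all $t$. Given $t$ and any $y$ with $\det_U(y)=\det_U(tt_1\alpha_n)$, apply the theorem to the tuple $(y,tt_2\alpha_n,\dots,tt_e\alpha_n)$. Comparing the sums at $t$ and $t'$ gives $h_\psi(y)=h_\psi(tt_1\alpha_n)$. Thus $h_\psi$ is constant on every fibre of $\det_U$, contrary to Proposition~\ref{h}.
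\end{proof}

\subsection{Non-vanishing modulo $\frp$}\label{nv}

\begin{theorem}\label{anmain}
For all but finitely many $\chi$, the point $z_\chi$ is primitive.
\end{theorem}

\begin{proof}
Let $\chi$ have conductor $\ell^n$ with $n$ large, and in particular $n\ge2m$. The prime $q\cO_K$ splits completely in $K[\ell^n]$. Hence $\Fr_q^2\in G_L$, and
\begin{equation}\label{sum}
\xi\bigl(z(\Fr_q^2)\bigr)=\sum_{\sigma\in\cG_n}\chi(\sigma)\theta(\sigma),\qquad\text{where }\theta(\sigma)=\xi\delta(\overline{\sigma Q})\in k_0.
\end{equation}
Explicitly, $\theta([t])=\phi(t\alpha_n)-\phi(t(1+\ell^{n-1}\vartheta)\alpha_n)$ for $t\in\cT$. We show that \eqref{sum} is nonzero.

For large $n$, the kernel of $\cG\to\cG_{n-1}$ is torsion-free, and it contains the kernel of $\cG\to\cG_n$ with index $\ell$. Since $\Gamma\cong\Z_\ell$, it follows that $\Delta$ maps isomorphically onto the kernel of $\chi$ in $\cG_n$.

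Put $w_b=1+b\ell^{n-m}\vartheta\in K_\ell^\times$. The map $b\mapsto[w_b]$ identifies $\Z/\ell^m$ with the kernel of $\cG_n\to\cG_{n-m}$, and it sends $\ell^{m-1}$ to $\rho$. So $\psi(b)=\chi([w_b])$ is an injective character, and
\[
\{\sigma\in\cG_n:\chi(\sigma)\in k_0\}=\Delta\times\{[w_b]:b\in\Z/\ell^m\}.
\]
Writing multiplication by $w_b$ in the basis $1,\ell^n\vartheta$ shows that
\[
w_b\alpha_n\in\alpha_n\,u(b/\ell^m)\GL_2(\Z_\ell).
\]
Therefore
\begin{equation}\label{whit}
\sum_{b\bmod\ell^m}\psi(b)\,\theta([tw_b])=\bigl(1-\chi(\rho)^{-1}\bigr)\,\phi_\psi(t\alpha_n)\qquad(t\in\cT).
\end{equation}

Suppose that \eqref{sum} vanishes. Multiply it by $\chi([t])^{-1}$ and take the trace from $k$ to $k_0$. Since $\mu_{\ell^2}\subset k_0$, the degree $[k:k_0]$ is a power of $\ell$, and every $\ell$-power root of unity outside $k_0$ has trace zero. We obtain
\[
\sum_{\sigma\in\Delta}\ \sum_{b\bmod\ell^m}\psi(b)\,\theta([tw_b]\sigma)=0\qquad\text{for all }t\in\cT.
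\]
By Lemma~\ref{genus}, each element of $\Delta$ is represented by exactly one product of some $t_i$ with distinct $\pi_v$. So by \eqref{whit} the last equation says that $\sum_ih_\psi(tt_i\alpha_n)=0$ for all $t$. This contradicts Proposition~\ref{indep}.
\end{proof}

\section{Proofs of the main theorems and the $p$-part of the BSD formula}\label{proofs}

\subsection{Proofs of Theorems~\ref{A} and~\ref{B}}
By Theorem~\ref{anmain}, the hypotheses of Theorem~\ref{algmain} hold for all but finitely many $\chi$. This proves Theorem~\ref{B}.

For such $\chi$, the module $A'_\chi(K)$ has rank one and $\Sel((V/T')_\chi)\cong F/\cO$. So the last term of \eqref{kummer} is zero. Choose $j_0$ so that the exceptional characters, for all $\frp\mid p$, factor through $\Gal(K_{j_0}/K)$. As $p\nmid[K_j:K]$, restriction identifies $\Sha(A'/K_{j_0})[p^\infty]$ with the $\Gal(K_j/K_{j_0})$-invariants of $\Sha(A'/K_j)[p^\infty]$. After extension of scalars, the complementary summand is a sum of isotypic components for non-exceptional characters. These all vanish, which proves Theorem~\ref{A}. \qed

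\subsection{Proof of Theorem~\ref{C}}
That $p\nmid c_1$ when $p^2\nmid N$ is \cite[Theorem~1.1]{Ce}. By the isogeny invariance of the BSD formula \cite[\S I.7]{Mi}, we may take $E=A$. Let $\omega$ be a N\'eron differential on $E$, and put $\|\omega\|^2=\int_{E(\C)}|\omega\wedge\bar\omega|$. Write $x\sim y$ if $x/y$ is a rational number that is a $p$-adic unit.

Let $j$ be large. Let $X_j$ be the set of characters of $\Gamma$ of order $\ell^j$, and put $d=\#X_j=\dim B_j$. These characters have a common conductor $\ell^n$, and
\[
L(B_j/K,s)=\prod_{\chi\in X_j}L(E/K,\chi,s).
\]
There is an isogeny of $\ell$-power degree between $\mathrm{Res}_{K_j/K}E$ and $B_j\times\mathrm{Res}_{K_{j-1}/K}E$. So, up to $\sim$, the period, regulator, Tamagawa product and torsion orders of $B_j$ are the quotients of those of $E/K_j$ by those of $E/K_{j-1}$.

By admissibility, the torsion and Tamagawa terms are prime to $p$. By Theorem~\ref{A}, $\Sha(B_j/K)[p^\infty]=0$. Hence the right side of the formula is $0$.

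The differential $\omega$ remains a N\'eron differential over $K_j$, because $K_j/\Q$ is unramified at the primes dividing $N$. The conductor--discriminant formula, with $\chi$ and $\chi^{-1}$ paired, then gives
\begin{equation}\label{period}
\Omega_{B_j}\sim\bigl(\|\omega\|^2/\sqrt{|D_K|}\bigr)^d.
\end{equation}

Put $P=\Tr_{K[\ell^n]/K_j}Q$. It lies in the kernel of the trace $E(K_j)\to E(K_{j-1})$, which is a $\Z[\mu_{\ell^j}]$-module. By Theorem~\ref{B}, this kernel has $\Z$-rank $d$, and the conjugates of $P$ generate a subgroup of finite index prime to $p$. Now view the characters as complex characters, so that the $z_\chi$ are nonzero elements of $E(K_j)\otimes\C$. The decomposition $P=\ell^{-j}\sum_{\chi\in X_j}z_\chi$ is orthogonal for the height pairing, and the discriminant of $\Q(\mu_{\ell^j})$ is a power of $\ell$ up to sign. Therefore
\begin{equation}\label{reg}
\mathrm{Reg}_{B_j}\sim\prod_{\chi\in X_j}\hat h_K(z_\chi),
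\end{equation}
where $\hat h_K$ is the N\'eron--Tate height over $K$.

By \eqref{constants}, some nonzero multiple of $\pi$ factors through $X_0(N)$. Applied to this parametrisation, the explicit Gross--Zagier formula \cite[Theorem~1.1]{CST} reads
\[
L'(E/K,\chi,1)=\frac{\|\omega\|^2}{c_1^2\,\ell^n\sqrt{|D_K|}}\cdot\frac{\hat h_K(z_\chi)}{|1-\chi(\rho)|^2}.
\]
Each $L(E/K,\chi,s)$ has sign $-1$, so it has a simple zero at $s=1$. Thus $B_j$ has analytic rank $d$. Since $\prod_\chi|1-\chi(\rho)|^2$ is a power of $\ell$, \eqref{period} and \eqref{reg} give
\[
L^*(B_j/K,1)\sim c_1^{-2d}\,\Omega_{B_j}\mathrm{Reg}_{B_j}\sim\Omega_{B_j}\mathrm{Reg}_{B_j}.
\]
So the left side of the formula is $0$ as well. \qed

\end{document}
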